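\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{enumerate}
\usepackage{xspace}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\okm}{\textnormal{\textsc{Ordered $k$-Median}}\xspace}
\newcommand{\kmedian}{\textnormal{\textsc{$k$-Median}}\xspace}
\newcommand{\kmeans}{\textnormal{\textsc{$k$-Means}}\xspace}
\newcommand{\kcenter}{\textnormal{\textsc{$k$-Center}}\xspace}
\newcommand{\ksupplier}{\textnormal{\textsc{$k$-Supplier}}\xspace}
\newcommand{\ballcov}{\textnormal{\textsc{Ball Covering}}\xspace}
\newcommand{\pkso}{\textnormal{\textsc{Priority $k$-Supplier with Outliers}}\xspace}

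\newcommand{\cost}{\mathrm{cost}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\unhit}{\mathrm{unhit}}
\newcommand{\unserved}{\mathrm{unserved}}
\newcommand{\rup}{\mathrm{up}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\ints}{\mathbb{Z}}

\allowdisplaybreaks
\begin{document}

\title{A Tight $(3+\epsilon)$-Approximation for \okm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We consider \okm, where $k$ facilities must be opened so as to minimize a
  weighted sum of the connection costs of the clients. The weight of a client
  depends on the rank of its cost, and larger costs receive larger weights.
  Byrka, Sornat, and Spoerhase gave a $(38+\epsilon)$-approximation algorithm
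  for this problem. The best ratio known so far is $5+\epsilon$, due to
  Chakrabarty and Swamy (2019). The special case \ksupplier rules out every
  ratio below $3$ unless $\mathsf{P}=\mathsf{NP}$.

  In this paper, we close the gap. For every fixed $\epsilon>0$ we give a
  deterministic polynomial-time $(3+\epsilon)$-approximation algorithm for
  arbitrary non-increasing weights.

  We reduce the problem to hitting a family of balls with penalties, and we
  follow a dual solution while the price of a facility grows in small steps, as
  Ahmadian, Norouzi-Fard, Svensson, and Ward did for \kmeans. The obstacle is
  that a small change of the price is amplified at every distance scale. We
  stop this amplification by splitting the scales into blocks of constant size
  and constructing the dual solution of each block independently of all the
  others. The same algorithm improves the ratio for \pkso from $1+3\sqrt3$ to
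  $5$.
\end{abstract}

\section{Introduction}

In center-based clustering we select $k$ facilities in a metric space and
connect each client to the nearest one. The result is a vector of connection
costs, and there are many ways to judge it. Taking the sum of its entries gives
\kmedian. Taking the largest entry gives \ksupplier, which is called \kcenter
when clients and facilities are the same points.

The \okm problem contains both objectives and interpolates between them. Given
weights $w_1\ge\dots\ge w_n\ge0$, we pay $w_\ell$ times the $\ell$-th largest
connection cost, summed over all $\ell$. This model has a long history in
location theory, for which we refer to Nickel and Puerto~\cite{NP}. Its main
algorithmic difficulty is that the contribution of a client depends on how all
other clients are served. We determine the best approximation ratio that is
achievable in polynomial time, up to an arbitrarily small $\epsilon$.

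\paragraph{Earlier work on \okm.}
Tamir~\cite{Tamir} gave an $\Oh(\log n)$-approximation for rectangular weight
vectors, that is, for the sum of the $\ell$ largest costs. Aouad and
Segev~\cite{AS} obtained the same ratio for general weights. Byrka, Sornat, and
Spoerhase~\cite{BSS} used randomized LP-rounding to obtain the ratios $15$ for
rectangular weights and $38+\epsilon$ in general. Chakrabarty and Swamy gave the
ratios $8.5+\epsilon$ and $18+\epsilon$, respectively~\cite{CS18}, and later a
$(5+\epsilon)$-approximation for general weights~\cite{CS19}. (Their papers
identify clients with facilities.) To our knowledge, $5+\epsilon$ is the best
polynomial-time ratio known, even for rectangular weights. The ratio
$3+\epsilon$ is known if the running time may be exponential in $k$; see Dai,
Li, and Peng~\cite{DLP}. On the negative side, it is $\mathsf{NP}$-hard to
approximate \ksupplier within any factor below $3$~\cite{HS}.

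\paragraph{Approximation algorithms for \kmedian.}
Cohen-Addad et al.~\cite{CGLSS} gave a $(2+\epsilon)$-approximation for
\kmedian. Recent preprints obtain ratios below $2$~\cite{Buhai,BGH} and the
optimal ratio $1+2/e+\epsilon$~\cite{OAI}. By the lower bound above, such
guarantees cannot extend to all ordered objectives. The known reductions from
\okm to a sum objective produce truncated costs such as $\max(c_{ij}-T,0)$, and
these satisfy no relaxed triangle inequality.

\paragraph{Approximation algorithms for covering with outliers.}
Charikar et al.~\cite{CKMN} gave a $3$-approximation for \ksupplier when a given
number of clients may be left unserved. In \pkso each client additionally has
its own radius. Bajpai et al.~\cite{BCCN} gave a $9$-approximation for this
problem, with better ratios when the radii are few or widely separated. Chekuri
and Song~\cite{ChS} improved the general ratio to $1+3\sqrt3\approx6.196$.

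\paragraph{Relation to the work of Ahmadian et al.~\cite{ANSW}.}
Our algorithm belongs to the Lagrangian framework of Jain and
Vazirani~\cite{JV}, from which we take the use of tight facilities, witnesses,
and a maximal conflict-free set. Archer, Rajagopalan, and Shmoys~\cite{ARS}
showed that this framework can open exactly $k$ facilities without further loss,
in exponential time. Ahmadian et al.\ made this efficient. Two of our
ingredients are adapted from their quasi-polynomial algorithm: repairing the
dual solution scale by scale after a small price increase, and exchanging the
open facilities one at a time. Their polynomial-time algorithm is much more
involved, and it is developed for distances and squared distances. We reach
polynomial time by a different argument.

\subsection{Our Results and Techniques}

We give a deterministic $(3+\epsilon)$-approximation algorithm for \okm with
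running time $(nm)^{\Oh(1/\epsilon^2)}$, where $n$ is the number of clients and
$m$ the number of facilities (Theorem~\ref{thm:main}). The constant $3$ cannot be
improved unless $\mathsf P=\mathsf{NP}$. As a by-product we obtain a
$5$-approximation for \pkso, and a $3$-approximation for any constant number of
distinct radii (Corollary~\ref{cor:priority}). All proofs are self-contained.
The argument has three parts.

First, we work with a covering problem. We are given balls around the clients,
and we pay a penalty for each ball without an open facility. Our goal is to pay
no more than the optimum, provided that we may triple all radii. The approach of
Ahmadian et al.\ achieves this if we can construct suitable dual solutions that
change slowly with the price of a facility. However, our bound on this change
grows by a factor $\poly(m)$ with each distinct radius, and we need
$\Omega(\log n)$ radii.

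Second, we remove this dependence when the radii form blocks of constant size
that are separated by a factor of $2$. This is the main new step. When we
construct the dual variables of a block, we \emph{reserve} at every facility the
full penalties of all balls of earlier blocks, whether or not their dual
variables use this amount. The blocks then do not influence each other. The
drawback is that a ball may be stopped by a facility that is not tight. In this
case, however, the facility lies in a much smaller ball that was stopped as
well. By induction there is an open facility near the smaller ball, and the
factor $2$ is exactly what keeps the total detour within three times the radius.

Third, we reduce \okm to such instances. The objective is a concave function of
the numbers of clients beyond each radius, and we linearize it by guessing a
monotone sequence of slopes. This is a variant of the guessing
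in~\cite{AS,BSS,CS19}. We create the gaps between the blocks with the shifting
technique of Hochbaum and Maass~\cite{HM}. They cost only a factor
$1+\Oh(\epsilon)$, because rounding the distances up does not change their
order.

\section{Definitions}\label{sec:definitions}

\begin{definition}
  An instance of \okm consists of a set $\calF$ of $m$ facilities, a set $\calC$
  of $n$ clients, a metric $c$ on $\calF\cup\calC$, an integer $1\le k\le m$, and
  weights $w_1\ge\dots\ge w_n\ge0$. For $S\subseteq\calF$ let
  $c_j(S)=\min_{i\in S}c_{ij}$, and let $c^\to_1(S)\ge\dots\ge c^\to_n(S)$ be the
  values $c_j(S)$, $j\in\calC$, in sorted order. We seek a set $S$ of $k$
  facilities that minimizes $\cost(S)=\sum_{\ell=1}^n w_\ell\,c^\to_\ell(S)$.
\end{definition}

The sets $\calF$ and $\calC$ may overlap, and distinct points may have distance
zero. We put $c_j(\emptyset)=\infty$. Adding a facility never increases the
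cost, so it suffices to find a set of at most $k$ facilities. We assume that
$m\ge2$, that $w_1=1$, and that the input is rational. Running times count
arithmetic operations, all of which are on numbers of polynomial length. We
write $(x)^+=\max(x,0)$.

\begin{definition}
  An instance of \ballcov consists of $\calF,\calC,c,k$ as above and a family
  $\calB$ of $N$ \emph{balls}. A ball $B$ has a \emph{center} $j_B\in\calC$, a
  \emph{radius} $r_B\ge0$, a \emph{scale} $s_B\ge r_B$, and a \emph{penalty}
  $p_B\in\ints_{\ge0}$. For $i\in\calF$ we write $i\in B$ if $c_{ij_B}\le r_B$.
  We say that $S\subseteq\calF$
  \[
    \text{\emph{hits} $B$ if } c_{j_B}(S)\le r_B,
    \qquad\text{and \emph{serves} $B$ if } c_{j_B}(S)\le r_B+2s_B .
  \]
  Let $\unhit(S)$ and $\unserved(S)$ be the total penalty of the balls that $S$
  does not hit and does not serve, respectively. Let $P=\sum_{B\in\calB}p_B$.
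\end{definition}

Different balls may contain the same facilities, and a ball may contain none.
For \okm we only use $s_B=r_B$, so that serving a ball means hitting the ball of
three times the radius. Larger scales occur only in
Corollary~\ref{cor:priority}.

\begin{definition}
  An instance of \ballcov is \emph{$L$-layered} if it comes with a partition of
  $\calB$ into non-empty \emph{blocks} $\calB_1,\dots,\calB_h$ such that the
  balls of each block have at most $L$ distinct scales, and $s_{B'}\le s_B/2$
  whenever $B'$ belongs to an earlier block than $B$. The balls of one block
  that have the same scale form a \emph{level}.
\end{definition}

The number $h$ of blocks is not restricted. Proofs that are omitted from the
main text are given in the appendix.

\section{Algorithmic Framework}\label{sec:framework}

Our algorithm for \ballcov has a \emph{dual part}, which constructs a dual
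solution for each integer price $\lambda$, and a \emph{primal part}, which scans
these solutions and opens facilities. This section provides the tools that do
not depend on the block structure. Throughout, we use the scaled penalties
$q_B=Mp_B$, where $M$ is a positive integer to be fixed in
Section~\ref{sec:layered}.

\subsection{LP-Relaxation and Duality}

The natural relaxation minimizes $\sum_Bq_Bx_B$ subject to
$x_B+\sum_{i\in B}y_i\ge1$ for all $B\in\calB$, $\sum_iy_i\le k$, and $x,y\ge0$.
We only use its dual. For a vector $\alpha$ indexed by balls, let
$\alpha(\calA)=\sum_{B\in\calA}\alpha_B$ and
$\load_\alpha(i)=\sum_{B\ni i}\alpha_B$. The dual is
\begin{align}
  \text{maximize}\quad \alpha(\calB)-k\lambda & \qquad\text{s.t.}\nonumber\\
  \load_\alpha(i)&\le\lambda && i\in\calF,\label{eq:dual-load}\\
  0\le\alpha_B&\le q_B && B\in\calB.\label{eq:dual-box}
\end{align}
We call $\alpha$ \emph{$\lambda$-feasible} if it satisfies~\eqref{eq:dual-load}
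and~\eqref{eq:dual-box}. A facility $i$ is \emph{tight} if
$\load_\alpha(i)=\lambda$, and a ball $B$ is \emph{saturated} if $\alpha_B=q_B$.

\begin{observation}\label{obs:duality}
  If $\alpha$ is $\lambda$-feasible and $O$ is a set of at most $k$ facilities,
  then $\alpha(\calB)-k\lambda\le M\cdot\unhit(O)$.
\end{observation}
\begin{proof}
  The balls hit by $O$ contribute at most
  $\sum_{i\in O}\load_\alpha(i)\le k\lambda$ to $\alpha(\calB)$. Every other ball
  $B$ contributes at most $Mp_B$.
\end{proof}

\subsection{Repairing a Single Level}

Let $\calA\subseteq\calB$, and let $v\in\ints_{\ge0}^{\calF}$ be a vector of
capacities. A vector $x\in\ints^{\calA}$ is \emph{maximal for $v$} if
$0\le x_B\le q_B$ for all $B\in\calA$, if $\load_x(i)\le v_i$ for all
$i\in\calF$, and if every $B\in\calA$ with $x_B<q_B$ contains a facility $i$
with $\load_x(i)=v_i$. After a small change of the capacities, maximality can be
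restored by a small change of $x$.

\begin{lemma}\label{lem:repair}
  Let $x$ be maximal for $v$, and let $v'\in\ints_{\ge0}^\calF$. In time
  $\poly(N,m)$ we can compute a vector $x'$ that is maximal for $v'$ and
  satisfies $\|x'-x\|_1\le(m^2+3m)\,\|v'-v\|_\infty$.
\end{lemma}

\subsection{Opening Facilities: Exchange Approach of Ahmadian et al.}

Suppose that we are given a $\lambda$-feasible vector $\alpha^\lambda$ for every
integer $\lambda\ge1$. Each facility $i$ that is tight for $\alpha^\lambda$
defines a \emph{star of price $\lambda$}. It consists of the facility $i$ and
the ball set $\{B\in\calB: i\in B,\ \alpha^\lambda_B>0\}$. This set is non-empty
because $\lambda\ge1$. Stars of different prices are regarded as different. A
\emph{packing} is a family $\calI$ of stars with pairwise disjoint ball sets,
and $S(\calI)$ denotes the set of their facilities. To \emph{extend $\calI$ at
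price $\lambda$} means to add stars of price $\lambda$ one by one, keeping
$\calI$ a packing, until no further such star can be added.

\begin{algorithm}[ht]
  \DontPrintSemicolon
  \small
  \KwData{a $\lambda$-feasible vector $\alpha^\lambda$ for $\lambda=1,2,\dots$, computed on demand}
  \KwResult{a set of at most $k$ facilities}
  $\calI\gets\emptyset$\;
  extend $\calI$ at price $1$\;
  \If{$|\calI|\le k$}{\Return $S(\calI)$\;}
  \For{$\lambda=2,3,\dots$}{
    \While{$\calI$ contains a star of price $\lambda-1$}{
      remove one star of price $\lambda-1$ from $\calI$\;
      extend $\calI$ at price $\lambda$\;
      \If{$|\calI|=k$}{\Return $S(\calI)$\;}
    }
  }
  \caption{Exchange}\label{alg:exchange}
\end{algorithm}

\begin{lemma}\label{lem:exchange}
  Suppose that $\|\alpha^\lambda-\alpha^{\lambda-1}\|_1\le\Delta$ for all
  $\lambda\ge2$. Then Algorithm~\ref{alg:exchange} stops at some price
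  $\lambda\le MP+1$ and returns a set $S$ with $|S|\le k$ such that, for
  $\alpha=\alpha^\lambda$,
  \begin{enumerate}[(i)]
  \item\label{item:dominate} every tight facility lies in a ball $B$ that has
    $\alpha_B>0$ and is hit by $S$,
  \item\label{item:paid} the balls hit by $S$ have total $\alpha$-value at least
    $k\lambda-k(\Delta+1)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Suppose that the algorithm does not stop at price $1$. Each pass of the
  while-loop decreases $|\calI|$ by at most one. Hence $|\calI|>k$ holds at the
  start of every pass. Moreover, at the start of iteration $\lambda$ all stars of
  $\calI$ have price $\lambda-1$. No load exceeds $MP$, so there is no star of
  price $MP+1$. If the algorithm reaches this price, then $|\calI|$ decreases by
  one in every pass until it equals $k$. Thus the algorithm stops, and
  $|S|\le|\calI|\le k$.

  The final packing has just been extended at price $\lambda$. So the star of
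  every tight facility shares a ball with a star of $\calI$, possibly with
  itself. This ball contains a facility of $S$, which
  proves~(\ref{item:dominate}).

  For $\lambda=1$ the bound in~(\ref{item:paid}) is not positive, and there is
  nothing to prove. For $\lambda\ge2$ the final packing has exactly $k$ stars.
  The ball set $\calA$ of a star of price $\lambda$ has $\alpha(\calA)=\lambda$.
  The ball set of a star of price $\lambda-1$ has
  $\alpha(\calA)\ge\alpha^{\lambda-1}(\calA)-\Delta=\lambda-1-\Delta$. These $k$
  sets are disjoint, and $S$ hits all their balls. This
  proves~(\ref{item:paid}).
\end{proof}

\section{Layered Instances}\label{sec:layered}

\begin{theorem}\label{thm:layered}
  There is a deterministic algorithm that, given an $L$-layered instance of
  \ballcov, computes in time $m^{\Oh(L)}\poly(N,P)$ a set $S$ of at most $k$
  facilities such that
  \[
    \unserved(S)\le\unhit(O)\qquad\text{for every $O\subseteq\calF$ with $|O|\le k$.}
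  \]
\end{theorem}

It remains to supply the dual part of the framework. We need dual solutions that
change slowly with $\lambda$, and for which property~(\ref{item:dominate}) of
Lemma~\ref{lem:exchange} implies that every unsaturated ball is served.

\subsection{Reserved Capacities}

For a block $\calB_b$, a facility $i$, and an integer $\lambda\ge0$, define
\[
  Q_b(i)=\sum_{B\in\calB_1\cup\dots\cup\calB_{b-1}:\ i\in B}q_B
  \qquad\text{and}\qquad
  u^\lambda_b(i)=\bigl(\lambda-Q_b(i)\bigr)^+ .
\]
The amount $Q_b(i)$ is reserved at $i$ for the earlier blocks, and
$u_b^\lambda(i)$ is the capacity left for $\calB_b$. Like the facility radii of
Mettu and Plaxton~\cite{MP}, these capacities depend only on the input and the
price. In particular, they do not depend on any dual variable.

\begin{definition}\label{def:admissible}
  A vector $\alpha\in\ints^\calB$ is \emph{$\lambda$-admissible} if the following
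  holds for every block $\calB_b$. Let $\calA_1,\calA_2,\dots$ be the levels of
  $\calB_b$ in order of increasing scale. Then, for every $t$, the restriction of
  $\alpha$ to $\calA_t$ is maximal for the \emph{residual capacities}
  \[
    u_b^\lambda(i)-\sum_{B\in\calA_1\cup\dots\cup\calA_{t-1}:\ i\in B}\alpha_B,
    \qquad i\in\calF.
  \]
\end{definition}

If the first $t-1$ levels satisfy this condition, then the residual capacities
of level $t$ are non-negative integers. The definition has two immediate
consequences. First, block $\calB_b$ contributes at most $u_b^\lambda(i)$ to the
load of $i$. Second, every unsaturated ball $B\in\calB_b$ contains a facility
$i$ with
\begin{equation}\label{eq:witness}
  \sum_{B'\in\calB_b:\ i\in B',\ s_{B'}\le s_B}\alpha_{B'}=u^\lambda_b(i).
\end{equation}
We call such a facility a \emph{witness} of $B$. A witness need not be tight.

\subsection{Analysis of the Algorithm}

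\begin{lemma}\label{lem:feasible}
  Every $\lambda$-admissible vector is $\lambda$-feasible.
\end{lemma}
\begin{proof}
  Constraint~\eqref{eq:dual-box} is part of maximality. Fix a facility $i$, and
  let $b$ be the largest index with $Q_b(i)\le\lambda$. It exists because
  $Q_1(i)=0$. The blocks before $\calB_b$ contribute at most $Q_b(i)$ to the load
  of $i$, and $\calB_b$ contributes at most $\lambda-Q_b(i)$. All later blocks
  have capacity zero at $i$.
\end{proof}

The next lemma shows that a price change is amplified only within a block. Its
bound does not depend on the penalties, and hence not on $M$.

\begin{lemma}\label{lem:stable}
  Let $\Delta=N(m+2)^{2L}$. We can compute a sequence $\alpha^0,\alpha^1,\dots$,
  in time $\poly(N,m)$ per vector, such that $\alpha^\lambda$ is
  $\lambda$-admissible for all $\lambda\ge0$ and
  $\|\alpha^\lambda-\alpha^{\lambda-1}\|_1\le\Delta$ for all $\lambda\ge1$.
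\end{lemma}
\begin{proof}
  Set $\alpha^0_B=0$ if $B$ contains a facility, and $\alpha^0_B=q_B$ otherwise.
  All capacities are zero for $\lambda=0$, so this vector is $0$-admissible.

  To obtain $\alpha^\lambda$ from $\alpha^{\lambda-1}$, we treat each block
  $\calB_b$ separately and process its levels in order of increasing scale. When
  we reach level $t$, the new values of the first $t-1$ levels determine its new
  residual capacities. We apply Lemma~\ref{lem:repair} to level $t$ with its old
  and new residual capacities. The resulting vector is $\lambda$-admissible.

  Let $D_t$ be the total $\ell_1$-change on the first $t$ levels of $\calB_b$,
  with $D_0=0$. Since $|u_b^\lambda(i)-u_b^{\lambda-1}(i)|\le1$, each residual
  capacity of level $t$ changes by at most $1+D_{t-1}$. By
  Lemma~\ref{lem:repair},
  \[
    1+D_t\le(1+D_{t-1})+(m^2+3m)(1+D_{t-1})\le(m+2)^2(1+D_{t-1}).
  \]
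  A block has at most $L$ levels, so it changes by at most $(m+2)^{2L}$. There
  are at most $N$ blocks.
\end{proof}

We now show that the reservation costs nothing in terms of distance.

\begin{lemma}\label{lem:serve}
  Let $\alpha$ be $\lambda$-admissible and let $S\subseteq\calF$. Suppose that
  every tight facility lies in a ball that has positive $\alpha$-value and is hit
  by $S$. Then $S$ serves every unsaturated ball.
\end{lemma}
\begin{proof}
  We use induction on the index of the block. Let $B\in\calB_b$ be unsaturated,
  and let $i\in B$ be a witness of $B$. We distinguish two cases.

  First, suppose that $i$ lies in an unsaturated ball $B'$ of an earlier block.
  By induction, $S$ serves $B'$. Going from $j_B$ via $i$ to $j_{B'}$ and from
  there to $S$ gives
  \[
    c_{j_B}(S)\le r_B+r_{B'}+(r_{B'}+2s_{B'})\le r_B+4s_{B'}\le r_B+2s_B,
  \]
  where the last step uses $s_{B'}\le s_B/2$.

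  Second, suppose that all balls of earlier blocks that contain $i$ are
  saturated. This includes the case $b=1$. These balls contribute exactly
  $Q_b(i)$ to the load of $i$. By~\eqref{eq:witness}, the balls of scale at most
  $s_B$ therefore contribute at least $Q_b(i)+u_b^\lambda(i)\ge\lambda$. By
  Lemma~\ref{lem:feasible}, the whole load of $i$ is at most $\lambda$. So $i$ is
  tight, and every ball $B'\ni i$ with $\alpha_{B'}>0$ has $s_{B'}\le s_B$. By
  assumption, $S$ hits one of these balls $B'$. Hence
  \[
    c_{j_B}(S)\le r_B+r_{B'}+r_{B'}\le r_B+2s_B. \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layered}]
  Let $\Delta=N(m+2)^{2L}$ and $M=k(\Delta+1)+1$. We run
  Algorithm~\ref{alg:exchange} on the sequence of Lemma~\ref{lem:stable}, whose
  vectors are feasible by Lemma~\ref{lem:feasible}. Let $S$ be the output, let
  $\lambda$ be the final price, and let $\alpha=\alpha^\lambda$.

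  Consider a ball that $S$ does not serve. It is not hit by $S$, and it is
  saturated by Lemma~\ref{lem:exchange}~(\ref{item:dominate}) and
  Lemma~\ref{lem:serve}. Using Lemma~\ref{lem:exchange}~(\ref{item:paid}) and
  then Observation~\ref{obs:duality}, we obtain
  \[
    M\cdot\unserved(S)\le\sum_{B\text{ not hit by }S}\alpha_B
    \le\alpha(\calB)-k\lambda+k(\Delta+1)\le M\cdot\unhit(O)+M-1 .
  \]
  Both $\unserved(S)$ and $\unhit(O)$ are integers, so
  $\unserved(S)\le\unhit(O)$.

  The algorithm visits at most $MP+1$ prices. There are at most $m$ stars of each
  price, so each price takes time $\poly(N,m)$. Since $M\le N\cdot m^{\Oh(L)}$,
  the bound on the running time follows.
\end{proof}

\subsection{Priorities and Outliers}

In \pkso we are given $\calF,\calC,c,k$, a radius $\rho_j>0$ for each client, and
an integer $0\le g<n$. We seek $k$ facilities $S$ and the smallest $\theta\ge0$
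such that $c_j(S)\le\theta\rho_j$ holds for all but at most $g$ clients. The
following consequence of Theorem~\ref{thm:layered} is not needed for our main
result.

\begin{corollary}\label{cor:priority}
  \pkso has a deterministic polynomial-time $5$-approximation algorithm. If there
  are at most $L$ distinct radii, then it has a $3$-approximation algorithm with
  running time $m^{\Oh(L)}\poly(n)$.
\end{corollary}

\section{Handling the Ordered Objective}\label{sec:ordered}

\begin{theorem}\label{thm:main}
  For every $\epsilon\in(0,1]$, \okm has a deterministic
  $(3+\epsilon)$-approximation algorithm that runs in time
  $(nm)^{\Oh(1/\epsilon^2)}$.
\end{theorem}

Let $z=\lceil30/\epsilon\rceil$ and $\delta=1/z$. Fix an optimal solution $O$,
and write $o_\ell=c^\to_\ell(O)$ and $\OPT=\cost(O)$. The algorithm guesses some
quantities that depend on $O$. This means that it tries all candidates, and in
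the end returns the cheapest solution found.

The first guess is $R=o_1$, which is one of at most $nm$ distances. Since
$w_1=1$, we have $R\le\OPT$. If $R=0$, we apply Theorem~\ref{thm:layered} to a
single block that has, for each client, a ball of radius $0$, scale $0$, and
penalty $1$. This gives a solution of cost zero. From now on let $R>0$.

\subsection{Distance Bucketing with Gaps}

For a \emph{shift} $\sigma\in\{0,\dots,z-1\}$ let
\[
  \Gamma_\sigma=\bigl\{R(1+\delta)^e:\ e\in\ints,\ \lfloor e/z\rfloor\not\equiv\sigma\pmod z\bigr\}.
\]
The exponents that occur form \emph{runs} of $z(z-1)$ consecutive integers, and
exactly $z$ exponents are missing between neighboring runs. The ratio across
such a gap is $(1+\delta)^{z+1}$, and
\begin{equation}\label{eq:gap}
  2\le(1+\delta)^{z}\le(1+\delta)^{z+1}\le4 .
\end{equation}
For $x>0$ let $\rup_\sigma(x)$ be the smallest element of $\Gamma_\sigma$ that is
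at least $x$. By~\eqref{eq:gap} we have $\rup_\sigma(x)\le4x$. Let
$r_1<\dots<r_H$ be the elements of $\Gamma_\sigma$ from
$r_1=\rup_\sigma(\delta R/n)$ to $r_H=\rup_\sigma(R)$. Then $R\le r_H\le4R$ and
$H=\Oh(z\log(nz))$. For $t<H$ let $d_t=r_{t+1}-r_t$. For $0\le x\le r_H$ let
$\hat x$ be the smallest of $r_1,\dots,r_H$ that is at least $x$. Finally, let
$\OPT_\sigma=\sum_\ell w_\ell\,\hat o_\ell$.

\begin{lemma}\label{lem:shift}
  There is a shift $\sigma$ with $\OPT_\sigma\le(1+\delta)(1+4\delta)\,\OPT$.
\end{lemma}
\begin{proof}
  Fix $x>0$, and let $e$ be the smallest integer with $R(1+\delta)^e\ge x$. The
  exponent $e$ is missing for exactly one shift. For this shift we use
  $\rup_\sigma(x)\le4x$, and for all others we have
  $\rup_\sigma(x)\le(1+\delta)x$. So the average of $\rup_\sigma(x)$ over all
  shifts is at most $(1-\delta)(1+\delta)x+4\delta x\le(1+4\delta)x$.

  For every shift we have $\hat o_\ell=\rup_\sigma(\max(o_\ell,\delta R/n))$.
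  Since $w_\ell\le1$, the average of $\OPT_\sigma$ is at most
  \[
    (1+4\delta)\sum_{\ell=1}^n w_\ell\Bigl(o_\ell+\frac{\delta R}{n}\Bigr)
    \le(1+4\delta)(\OPT+\delta R)\le(1+4\delta)(1+\delta)\,\OPT. \qedhere
  \]
\end{proof}

We guess such a shift $\sigma$. On rounded distances, the objective depends only
on the number of clients beyond each radius. To state this, let
$W(x)=w_1+\dots+w_x$ for $x=0,\dots,n$.

\begin{observation}\label{obs:counts}
  If $r_H\ge v_1\ge\dots\ge v_n\ge0$, then
  \[
    \sum_{\ell=1}^n w_\ell\,\hat v_\ell
    =r_1W(n)+\sum_{t<H}d_t\,W\bigl(|\{\ell:v_\ell>r_t\}|\bigr).
  \]
\end{observation}
\begin{proof}
  We have $\hat v_\ell=r_1+\sum_{t<H:\,v_\ell>r_t}d_t$, and each set
  $\{\ell:v_\ell>r_t\}$ is a prefix of $\{1,\dots,n\}$.
\end{proof}

In particular, with $n^*_t=|\{\ell:o_\ell>r_t\}|$ we have
\begin{equation}\label{eq:opt-counts}
  \OPT_\sigma=r_1W(n)+\sum_{t<H}d_t\,W(n_t^*).
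\end{equation}

\subsection{Guessing Slopes}

The function $W$ is concave. For each $t<H$ we bound it from above by a linear
function that is nearly exact at $n_t^*$. Let $K=\Oh(z\log(nz))$ be the smallest
integer with $(1+\delta)^{-K}\le\delta/n$, and put $w_{n+1}=0$. The \emph{slope}
$a_t$ is the smallest element of $\{(1+\delta)^{-e}:e=0,\dots,K\}$ that is at
least $w_{n_t^*+1}$. Let $\beta_t=\sum_{\ell=1}^n(w_\ell-a_t)^+$.

\begin{lemma}\label{lem:slopes}
  For every $t<H$ we have
  \begin{enumerate}[(i)]
  \item\label{item:upper} $W(x)\le\beta_t+a_tx$ for all $x\in\{0,\dots,n\}$,
  \item\label{item:tangent} $\beta_t+a_tn_t^*\le(1+2\delta)\,W(n_t^*)$.
  \end{enumerate}
\end{lemma}

The numbers $n_t^*$ are non-increasing in $t$, so $a_1\le\dots\le a_{H-1}$. There
are $\binom{H-1+K}{K}\le2^{H+K}=(nz)^{\Oh(z)}$ non-decreasing sequences of this
length over $K+1$ values. Hence we can guess all slopes.

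\subsection{Reduction and Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Given $R$, $\sigma$, and the slopes, let $\eta=\delta R/(nH)$ and define
  \[
    p_t=\lceil d_ta_t/\eta\rceil\quad\text{for }t<H,
    \qquad p_H=1+n\sum_{t<H}p_t .
  \]
  For each client $j$ and each $t\le H$ we create a ball with center $j$, radius
  and scale $r_t$, and penalty $p_t$. Two balls are in the same block if their
  radii belong to the same run, and the blocks are ordered by increasing radii.
  By~\eqref{eq:gap} the instance is $z^2$-layered. Let $S$ be the set computed by
  Theorem~\ref{thm:layered}.

  Suppose that all guesses are correct. The set $O$ hits every ball of radius
  $r_H$, so
  \[
    \unserved(S)\le\unhit(O)=\sum_{t<H}p_tn_t^*<p_H .
  \]
  Hence $S$ serves every ball of radius $r_H$, that is, $c_j(S)\le3r_H$ for all
  clients $j$. Let $n_t$ be the number of clients with $c_j(S)>3r_t$. Then
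  $\unserved(S)=\sum_{t<H}p_tn_t$. Since $d_ta_t\le\eta p_t\le d_ta_t+\eta$, we
  get
  \begin{equation}\label{eq:linear}
    \sum_{t<H}d_ta_tn_t\le\eta\sum_{t<H}p_tn_t\le\eta\sum_{t<H}p_tn^*_t
    \le\sum_{t<H}d_ta_tn_t^*+\delta R .
  \end{equation}
  We apply Observation~\ref{obs:counts} to $v_\ell=c^\to_\ell(S)/3$ and obtain
  \begin{align*}
    \tfrac13\cost(S)
    &\le r_1W(n)+\sum_{t<H}d_t\,W(n_t)\\
    &\le r_1W(n)+\sum_{t<H}d_t(\beta_t+a_tn_t)
      &&\text{by Lemma~\ref{lem:slopes}~(\ref{item:upper})}\\
    &\le r_1W(n)+\sum_{t<H}d_t(\beta_t+a_tn^*_t)+\delta R
      &&\text{by~\eqref{eq:linear}}\\
    &\le(1+2\delta)\,\OPT_\sigma+\delta R
      &&\text{by Lemma~\ref{lem:slopes}~(\ref{item:tangent}) and~\eqref{eq:opt-counts}}\\
    &\le\bigl((1+2\delta)(1+\delta)(1+4\delta)+\delta\bigr)\,\OPT
      &&\text{by Lemma~\ref{lem:shift}.}
  \end{align*}
  The last factor equals $1+8\delta+14\delta^2+8\delta^3$, which is at most
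  $1+10\delta$ because $\delta\le1/30$. Therefore
  $\cost(S)\le(3+30\delta)\OPT\le(3+\epsilon)\OPT$.

  It remains to bound the running time. There are at most
  $nm\cdot z\cdot(nz)^{\Oh(z)}$ guesses. For every guess we have $a_t\le1$ and
  $\sum_{t<H}d_t\le4R$, and thus $\sum_{t<H}p_t\le H+4R/\eta=H+4nHz$. So the
  instance has $N=nH$ balls and total penalty $P=\Oh(n^3Hz)$. By
  Theorem~\ref{thm:layered}, each guess takes time $m^{\Oh(z^2)}\poly(n,z)$. The
  total is $(nm)^{\Oh(1/\epsilon^2)}$.
\end{proof}

The matching lower bound is the classical one for \ksupplier~\cite{HS}. We recall
its short proof in the appendix.

\begin{observation}\label{obs:hardness}
  Unless $\mathsf P=\mathsf{NP}$, no polynomial-time algorithm approximates \okm
  within a factor smaller than $3$.
\end{observation}

\section{Concluding Remarks and Open Questions}

The approximation threshold of \okm is $3$, for general and for rectangular
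weight vectors. We mention three questions that remain. First,
Theorem~\ref{thm:main} also holds for $\calF=\calC$, but
Observation~\ref{obs:hardness} does not cover this case, where \kcenter only
gives a lower bound of $2$. Second, a polynomial-time version of
Theorem~\ref{thm:layered} for arbitrary radii would give a $3$-approximation for
\pkso. Third, one may ask for the threshold under an arbitrary monotone
symmetric norm, where Chakrabarty and Swamy~\cite{CS19} obtain the ratio
$408+\epsilon$. Such a norm is a maximum of many ordered objectives, whereas
both our shift and our penalties are chosen for a single one.

\appendix

\section{Missing Proofs for Section~\ref{sec:framework}}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
  Let $d=\|v'-v\|_\infty$. We start from $x$ and proceed in two phases.

  In the first phase we go through the facilities. If the current load of $i$
  exceeds $v_i'$, we lower the variables of balls containing $i$, keeping them
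  non-negative integers, until the load equals $v'_i$. This is possible because
  $v_i'\ge0$. Loads only decrease in this phase, so the excess of each facility
  is at most $d$. The total decrease is therefore at most $md$, and afterwards
  all capacities $v'$ are respected.

  In the second phase we go through the balls $B\in\calA$. We raise the variable
  of $B$ until it equals $q_B$ or some facility $i\in B$ has load $v_i'$. Each
  increase is an integer. Loads only increase in this phase, so the resulting
  vector $x'$ is maximal for $v'$.

  It remains to bound the total increase. A ball with $x_B=q_B$ can only regain
  what it lost in the first phase, so these balls gain at most $md$ in total.
  Every other ball contains a facility $i$ with $\load_x(i)=v_i$. After the first
  phase, such a facility has load at least $v_i-md\ge v_i'-(m+1)d$. Hence the
  balls containing it gain at most $(m+1)d$ in total. There are at most $m$ such
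  facilities, and thus
  \[
    \|x'-x\|_1\le md+md+m(m+1)d=(m^2+3m)\,d. \qedhere
  \]
\end{proof}

\section{Missing Proofs for Section~\ref{sec:layered}}

\begin{proof}[Proof of Corollary~\ref{cor:priority}]
  The optimal value $\theta$ is one of the at most $nm$ ratios $c_{ij}/\rho_j$.
  We try all of them and keep the best solution found. For each client $j$ we
  create a ball with center $j$, radius $\theta\rho_j$, and penalty $1$. For the
  correct value of $\theta$, an optimal solution $O$ has $\unhit(O)\le g$. So for
  any choice of scales and blocks that makes the instance layered,
  Theorem~\ref{thm:layered} returns a set that serves all but at most $g$ balls.

  If there are at most $L$ distinct radii, we set $s_B=r_B$ and use a single
  block. The center of a served ball $B$ is then within distance $3r_B$ of an
  open facility. The same choice, with $L=1$, handles the case $\theta=0$ for
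  arbitrary $\rho_j$.

  In the general case with $\theta>0$, let $s_B$ be the smallest number of the
  form $2^e$, $e\in\ints$, that is at least $r_B$. We use one block for each
  scale that occurs, so the instance is $1$-layered. The center of a served ball
  $B$ is within distance $r_B+2s_B\le5r_B$ of an open facility.
\end{proof}

\section{Missing Proofs for Section~\ref{sec:ordered}}

\begin{proof}[Proof of Lemma~\ref{lem:slopes}]
  For~(\ref{item:upper}), sum the inequality $w_\ell\le(w_\ell-a_t)^++a_t$ over
  $\ell\le x$.

  For~(\ref{item:tangent}), write $x=n^*_t$. Either $a_t$ is the smallest
  candidate, and then $a_t\le\delta/n$, or $a_t/(1+\delta)<w_{x+1}$. In both
  cases
  \[
    w_{x+1}\le a_t\le(1+\delta)w_{x+1}+\delta/n .
  \]
  By the first inequality, the terms of $\beta_t$ with $\ell>x$ vanish. By the
  second, $a_t\le(1+\delta)w_\ell+\delta/n$ for all $\ell\le x$. Therefore
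  \[
    \beta_t+a_tx=\sum_{\ell\le x}\max(w_\ell,a_t)\le(1+\delta)W(x)+\delta x/n .
  \]
  Finally, $x/n\le W(x)$. Indeed, both sides vanish for $x=0$, and otherwise
  $x/n\le1=w_1\le W(x)$.
\end{proof}

\begin{proof}[Proof of Observation~\ref{obs:hardness}]
  Take an instance of \textsc{Set Cover} with budget $k$. Create a facility for
  each set and a client for each element. The distance between a set and an
  element is $1$ if the set contains the element, and $3$ otherwise. Any two
  distinct facilities, and any two distinct clients, have distance $2$. This is a
  metric. With $w=(1,0,\dots,0)$, a solution has cost $1$ if it is a set cover
  and cost $3$ otherwise. An approximation ratio below $3$ would therefore decide
  \textsc{Set Cover}.
\end{proof}

\end{document}
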